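\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}\newcommand{\wt}{\widetilde}
\newcommand{\Ig}{\mathrm{Ig}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\bm}{\mathbf m}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\obs}{obs}

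\begin{document}

\title{Shintani lifting in odd weight via the metaplectic Igusa tower of genus $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Shintani lifting, and its $p$-adic interpolation by Stevens and Park, produces classical forms only from eigenforms of even weight. We show, in every genus $n$, that forms of odd weight lift to \'etale cohomology in characteristic $p$. The ordinary Igusa tower of the Siegel variety has a double cover with commuting actions of Frobenius and of the metaplectic group $\mathrm{Mp}_{2n}$ away from $p$. We prove a stable trace formula for its cohomology, for all levels and all genuine Hecke operators. We deduce that eigenforms of spin weight on a definite $\mathrm{GSpin}_{2n+1}$, of finite slope at $p$ and Steinberg at one other prime, occur in this cohomology, with Frobenius acting through $U_p$.
\end{abstract}

\maketitle
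\tableofcontents

\subsection{Introduction.}\

Shimura \cite{Shm} attached an eigenform of weight $2w-1$ to an eigenform of half-integral weight $w$, and Shintani \cite{Shn} constructed a map in the opposite direction. Stevens \cite{St} interpolated Shintani's map along Hida families, and Park \cite{Pa} did so along Coleman families. Their results leave two asymmetries. First, the integral weight side is cohomological, while the half-integral weight side consists only of $q$-expansions. Second, the lifted family is identified with a classical object only above forms of even weight. A $p$-adic family also passes through classical forms of odd weight $2w-1$, with nebentypus odd at $p$. Above these the ``half-integral'' weight $w$ is an integer.

The aim of this paper is to show that the missing lifts are the missing cohomology classes, and to show it for the metaplectic group of any rank. The classes live on a variety in characteristic $p$.

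In section 1 we construct this variety. On the ordinary Igusa tower $\Ig$ of genus $n$ the Hodge line bundle has a canonical generator. The theta series provides a square root of the bundle, and the square roots of the generator form an \'etale double cover $\wt\Ig$. The metaplectic group away from $p$ acts on $\wt\Ig$, and it commutes with a Frobenius operator $\Phi$.

In section 2 we count fixed points on $\wt\Ig$ and stabilize the result (Theorem \ref{stable}). The formula holds for every genuine test function and involves all the endoscopic groups $\SO_{2n'+1}\times\SO_{2n''+1}$. The characters which appear at the real place do not belong to these groups. They are characters of their spin covers, and the resulting sign ambiguity is cancelled by a Teichm\"uller character at $p$. This is the source of the odd weights.

In section 3 we prove the main theorem (Theorem \ref{main}). Let $\lambda$ be a dominant weight of $\mathrm{Sp}_{2n}$. Let $\cA_m$ be the space of automorphic forms of weight $\lambda+(\frac12,\dots,\frac12)$ on a definite group $\mathrm{GSpin}_{2n+1}$, of level $p^m$ at $p$ and with Teichm\"uller central character. For corresponding Hecke operators $f$ and $f'$ satisfying a stability condition at one prime, we prove that
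\[
\sum_i(-1)^i\tr\big(\Phi^r\langle a\rangle f\,\big|\,H^i_c(\wt\Ig_m,\mathcal V_\lambda)^-\big)
=\tfrac12\,(c\,p^{n/2})^r\,\tr\big(U_p^r\langle a\rangle f'\,\big|\,\cA_m\big)
\]
for all $r\ge1$. Here $\langle a\rangle$ is a diamond operator and $c$ is a fourth root of unity. It follows that every eigenform of finite slope in $\cA_m$ which is Steinberg at that prime lifts to a cohomology class of $\wt\Ig_m$. For $n=1$ the coefficients have weight $w=\lambda+2$ and the eigenforms have weight $2w-1$, which is Shimura's rule with $w$ an integer.

Several earlier works should be mentioned. Hida \cite{Hi} and Ramsey \cite{Ra1,Ra2} developed $p$-adic forms of half-integral weight and interpolated the Shimura lifting. Like Ramsey, we use the theta series to algebraize the metaplectic cover. Over $\C$, the correspondence between $\mathrm{Mp}_{2n}$ and $\SO_{2n+1}$ is due to Gan and Ichino \cite{GI}; it does not involve spin weights. Trace formulas for Igusa varieties of linear groups are due to Harris and Taylor \cite{HT}, Shin \cite{Shin}, and Bertoloni Meli and Shin \cite{BMS}, and we follow their method, which goes back to Langlands and Kottwitz. Our local input is W.-W.~Li's endoscopy for $\mathrm{Mp}_{2n}$ \cite{Li1,Li2,Li3}, which builds on work of Adams \cite{Ad} and Renard, together with Luo's fundamental lemma \cite{Luo}. We use the Steinberg prime as in \cite{Ko} and \cite{KS}. Shi and Zhao \cite{SZ} study a related local phenomenon, in which parameters that are missing for a covering group reappear on its inner forms.

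Our results have two limits. They concern the alternating sum of the cohomology groups and not the individual degrees. Also, we interpret the formula spectrally only under the condition at an auxiliary prime; the other endoscopic terms are computed but are left in geometric form. We do not use Arthur's classification.

\section{Cohomological approach to metaplectic forms in characteristic $p$}

Throughout, $p$ is an odd prime and $n\ge1$. We fix an isomorphism $\C\cong\C_p$. Let $\cO$ be the ring of integers of $\C_p$ and $k$ its residue field. For $u$ in $\cO^\times$ or $k^\times$, let $[u]$ be the Teichm\"uller representative. Square roots of positive real numbers are positive. We write $\A^p$ for the finite adeles away from $p$, and $U_m\subset\GL_n(\Z_p)$ for the principal congruence subgroup of level $p^m$, $m\geq1$.

Let $\Lambda=\Lambda^+\oplus\Lambda^-$ be the standard symplectic lattice of rank $2n$, and let $G=\mathrm{Sp}(\Lambda)$. For $b\in\GL_n$, let $\bm(b)\in G$ act by $b$ on $\Lambda^-$ and by ${}^tb^{-1}$ on $\Lambda^+$. A tilde denotes the metaplectic double cover. The groups $G(\Q)$ and $G(\Z_p)$ lift uniquely to $\wt G(\A)$ and $\wt G(\Q_p)$. Elements which commute in $G$ have commuting lifts. A function on $\wt G$ is \emph{genuine} if it is odd under the kernel of the covering. Test functions are locally constant and compactly supported.

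\subsection{The square root of the Hodge bundle}\

For an open subgroup $K$ of the principal congruence subgroup $K(4)\subset G(\widehat\Z^p)$, let $X_K$ be the moduli scheme over $\cO$ of principally polarized abelian schemes of dimension $n$ with symplectic level $K$ structure. It is smooth with connected fibres \cite{FC}. Let $\omega$ be its Hodge line bundle and $\Omega_K\to X_K$ the $\mathbb G_m$-torsor of generators of $\omega$.

Let $\cD$ be the set of pairs $(\tau,w)$, where $\tau$ is a positive complex structure on $\Lambda_\R$ and $w$ is a non-zero complex volume form on $(\Lambda_\R,\tau)$. The group $\wt G(\R)$ acts on the connected double cover $\wt\cD$. So does $\C^\times$, with $d$ covering multiplication of $w$ by $d^2$. Suppose that $\delta\in G(\R)$ fixes $\tau$ and has eigenvalues $x_1,\dots,x_n$ on the complex dual of $(\Lambda_\R,\tau)$. A lift $\tilde\delta$ then acts on the fibre of $\wt\cD$ at $\tau$ by a scalar $z(\tilde\delta)$, and
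\begin{equation}\label{z}
z(\tilde\delta)^2=x_1\cdots x_n .
\end{equation}
We lift $K(4)$ to $\wt G(\A^p)$ by the splitting which fixes $\theta(\tau)=\sum_{y\in\Z^n}e^{\pi i\,{}^ty\tau y}$.

\begin{lem}\label{cover}
There are finite \'etale double covers $\wt\Omega_K\to\Omega_K$ over $\cO$, which are $\mathbb G_m$-torsors over $X_K$, with
\[
\wt\Omega_K(\C)=G(\Q)\backslash\big(\wt\cD\times^{\pm1}\wt G(\A_f)\big)/G(\Z_p)K .
\]
The right action of $\wt G(\A^p)$ on this tower extends over $\cO$.
\end{lem}

\begin{proof}
The double quotient is the set of non-zero vectors in a square root of $\omega_\C$, and $\theta$ is a section of this square root. By the $q$-expansion principle, $\theta^2$ is a section of $\omega$ on the model of $X_{K(4)}$ over $W(k)$, and it is non-zero on the special fibre. Its divisor is therefore $2E$ for a horizontal divisor $E$, which is Cartier because the model is regular. We take for $\wt\Omega_K$ the torsor of generators of the pullback of $\cO(E)$, mapped to $\Omega_K$ by squaring.

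The group $G(\A^p)$ acts on the tower $\Omega_K$ through prime-to-$p$ quasi-isogenies. To lift this action we use the following fact.

\smallskip
$(*)$ \emph{If $Y$ is smooth over $\cO$, an isomorphism over $Y(\C)$ between finite \'etale covers of $Y$ extends uniquely over $Y$.}
\smallskip

\noindent Indeed, the isomorphism is algebraic by the Riemann existence theorem, and $Y$ is integrally closed in its generic fibre. Uniqueness shows that the extensions form an action.
\end{proof}

\subsection{The metaplectic Igusa tower and its cohomology}\

Let $I_{m,K}\to X_K$ classify closed immersions $\iota:\Lambda^+\otimes\mu_{p^m}\to A$ with isotropic image. It is \'etale over $X_K$, by the rigidity of groups of multiplicative type. Its complex fibre is the Siegel variety whose level at $p$ is the pointwise stabilizer of $\Lambda^+/p^m$. Its special fibre $\Ig_{m,K}$ is the Igusa variety, a $\GL_n(\Z/p^m)$-torsor over the ordinary locus. On $\Ig_{m,K}$ the bundle $\omega$ has a generator $w_{\rm can}$, defined by $\iota^*w_{\rm can}=\bigwedge_j dT_j/T_j$.

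\begin{defn}
The \emph{metaplectic Igusa variety} $\wt\Ig_{m,K}$ is the pullback of $\wt\Omega_K\to\Omega_K$ along $w_{\rm can}$. Its points are the pairs $(x,s)$ with $x\in\Ig_{m,K}$ and $s^2=w_{\rm can}(x)$.
\end{defn}

By Lemma \ref{cover}, $\wt G(\A^p)$ acts on this tower. We now define two kinds of operators at $p$.

An element $a\in\GL_n(\Z_p)$ acts on $I_{m,K}$ by $\iota\mapsto\iota\circ{}^ta^{-1}$. Over $\C$ this is right translation by $\bm(a)$. It multiplies $w_{\rm can}$ by $\det a$. So each $d\in k$ with $d^2=\det a$ gives an automorphism $(a,d):(x,s)\mapsto(xa,ds)$ of $\wt\Ig_{m,K}$.

For a point of $I_{m+2,K}$, let $\pi:A\to A'$ be the quotient by $\iota(\Lambda^+\otimes\mu_{p^2})$. Transport the polarization and the level structure to $A'$ by $p^{-1}\pi$, and define $\iota'$ by $\iota'\circ p^2=\pi\circ\iota$. This is a map $\Phi:I_{m+2,K}\to I_{m,K}$. The isogeny $\check\pi=p^2\pi^{-1}$ is \'etale, so $w\mapsto\check\pi^*w$ lifts $\Phi$ to the torsors $\Omega$. Over $\C$ this lift is right translation by $\bm(p)$ followed by multiplication by $p^n$.

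Fix a lift $\tilde t\in\wt G(\Q_p)$ of $\bm(p)$. Right translation by $\tilde t$, followed by multiplication by $p^{n/2}$, lifts $\Phi$ to $\wt\Omega$ over $\C$, and hence over $\cO$ by $(*)$. Since $\check\pi\circ\iota'=\iota$, we have $\check\pi^*w_{\rm can}=w_{\rm can}$. Thus we get an endomorphism of the tower $\wt\Ig$, again written $\Phi$. It commutes with the $(a,d)$ and with $\wt G(\A^p)$, as one sees over $\C$. In particular it acts on each $\wt\Ig_{m,K}$.

\begin{lem}\label{frob}
For $N$ sufficiently divisible, $\Phi^N$ is the Frobenius endomorphism of a model of $\wt\Ig_{m,K}$ over $\mathbb F_{p^{2N}}$.
\end{lem}

\begin{proof}
In characteristic $p$, the isogeny $\pi$ is the relative Frobenius $A\to A^{(p^2)}$. If $p^N\equiv1$ modulo the level of $K$, then $\Phi^N$ is therefore the Frobenius of $\Ig_{m,K}$. The double cover descends to a finite field. Two lifts of Frobenius to it differ by a deck transformation, so they have a common power.
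\end{proof}

Let $V_\lambda$ be the irreducible representation of $G$ of highest weight $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$. Fix a prime $\ell_0\ne p$ and an isomorphism $\overline\Q_{\ell_0}\cong\C$. The $\ell_0$-adic Tate module turns $V_\lambda$ into a local system $\mathcal V_\lambda$. It is equivariant for all the operators above, through the quasi-isogenies which define them.

\begin{defn}
Let $H^i_m=\varinjlim_KH^i_c(\wt\Ig_{m,K},\mathcal V_\lambda)^-$, where the superscript denotes the part on which the deck transformation acts by $-1$. It is an admissible genuine representation of $\wt G(\A^p)$. The operator $\Phi$ acts by pullback, and $\langle a\rangle=[d]^{-1}(a,d)^*$ does not depend on $d$. For a genuine test function $f$ on $\wt G(\A^p)$ we put
\[
L_m(r,a,f)=\sum_i(-1)^i\tr\big(\Phi^r\langle a\rangle f\mid H^i_m\big).
\]
\end{defn}

\section{The stable trace formula}

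We first recall Li's transfer, in the form needed for classes which may be singular. We then compute $L_m(r,a,f)$ by lifting the fixed points to characteristic zero. The product formula for the transfer factors converts the sign of each fixed point into a stable expression.

\subsection{Conjugacy classes and metaplectic transfer}\label{classes}\

Let $F$ be $\Q$ or one of its completions. Let $P\in F[X]$ be monic and self-reciprocal of degree $2n$, with $P(\pm1)\ne0$. A semisimple element of $G(F)$ has \emph{type $P$} if its characteristic polynomial is $P$. A semisimple element of an odd special orthogonal group has type $P$ if its characteristic polynomial is $(X-1)P$. We use the following standard description of these classes.

An element $\delta\in G(F)$ of type $P$ defines a skew-hermitian form over the \'etale algebra $F[\delta]$, with the involution $\delta\mapsto\delta^{-1}$. The conjugacy class of $\delta$ corresponds to the isometry class of this form, and the centralizer is its unitary group. In the orthogonal case the same holds for a hermitian form on the complement of the fixed line. Over $\Q_\ell$ such a form is classified by one sign, its discriminant, for each self-reciprocal irreducible factor of $P$. All sign vectors occur in $G(\Q_\ell)$. In an orthogonal group the only condition is that the product of the signs is prescribed by the Hasse invariant.

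All the centralizers of a given type are inner forms of each other. We give them compatible measures, and write $e(\delta)$ for the Kottwitz sign of the centralizer of $\delta$ \cite{Ko}. For a test function $h$ on a product of two odd orthogonal groups, put
\[
SO_{P',P''}(h)=\sum_\gamma e(\gamma)O_\gamma(h),
\]
where $\gamma$ runs over the classes of type $(P',P'')$ and $O_\gamma$ is the orbital integral. For a single group we write $SO_P(h)$.

Let $\psi$ be one of the two standard characters of $\A/\Q$; we choose between them in Lemma \ref{values}. Let $\Theta$ be the character of the local Weil representation attached to $\psi$, and let $\Theta'$ be the character of its even part minus that of its odd part. Both are continuous and non-zero at elements without the eigenvalues $\pm1$.

By a \emph{factorization} of $P$ we mean an equation $P(X)=P'(X)P''(-X)$ with coprime monic self-reciprocal factors, of degrees $2n'$ and $2n''$. If $P'$ has roots $x_i^{\pm1}$ and $P''$ has roots $y_j^{\pm1}$, put
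\[
R=\prod_{i,j}(x_i+x_i^{-1}+y_j+y_j^{-1})\in F^\times,\qquad D=P'(-1)P''(-1)R^2 .
\]
For regular elements, $D$ is the ratio of the Weyl discriminants of $G$ and $\SO_{2n'+1}\times\SO_{2n''+1}$. A factorization splits an element $\tilde\delta$ of type $P$ as a product $\tilde\delta'\tilde\delta''$. Li's transfer factor is
\[
\Delta_{P',P''}(\tilde\delta)=\Delta_0\cdot\frac{\Theta'(\tilde\delta')}{|\Theta'(\tilde\delta')|}\cdot\frac{\Theta(\tilde\delta'')}{|\Theta(\tilde\delta'')|},
\qquad
\Delta_0=\sgn_{E''}\big(P'(\delta'')(-\delta'')^{-n'}P'(-1)\big).
\]
Here $E''$ is $F[\delta'']$ with its factors repeated according to multiplicity, and $\sgn_{E''}$ is the norm residue character of $E''$ over the subalgebra fixed by the involution.

\begin{prop}[Li]\label{transfer}
\

\begin{enumerate}
\item If $\delta\in G(\Q)$ and the factorization is defined over $\Q$, then $\prod_v\Delta_{P',P''}(\tilde\delta_v)=1$, where $(\tilde\delta_v)$ represents the image of $\delta$ in $\wt G(\A)$.
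\item On the classes of type $P$ in $G(\Q_\ell)$, the ratio $\Delta_{P',P''}/\Delta_{P,1}$ is a constant times the product of the discriminant signs which belong to the factor $P''(-X)$.
\item For a genuine test function $f$ on $\wt G(\Q_\ell)$ there are test functions $f^{n',n''}$ on the split groups $\SO_{2n'+1}\times\SO_{2n''+1}$ such that, for all $P$ and all factorizations,
\[
\sum_{\delta\text{ of type }P}e(\delta)\,\Delta_{P',P''}(\tilde\delta)\,O_{\tilde\delta}(f)=|D|_\ell^{-1/2}\,SO_{P',P''}(f^{n',n''}).
\]
For almost all $\ell$, the unit of the spherical Hecke algebra transfers to the unit.
\end{enumerate}
\end{prop}

\begin{proof}
For separable $P$ these are the product formula, the cocycle property, the transfer theorem and the fundamental lemma of \cite{Li1}. Singular classes are treated in \cite{Li2}; we recall the reduction in our case. Diagonalizing the skew-hermitian form writes $\delta$ as an orthogonal sum of regular elements. The functions $\Theta$ and $\Theta'$ are multiplicative in orthogonal sums. The sign $\Delta_0$ depends only on the polynomials, and its product formula is class field theory. This gives (1) and (2).

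For (3), take an elliptic maximal torus of the centralizer. It transfers to all inner forms. Let $t$ be a generic element of it near $1$. In the Shalika expansion of $O_{\tilde\delta t}(f)$, the term which is homogeneous of degree zero is $C\,e(\delta)O_{\tilde\delta}(f)$, where $C\ne0$ is the same for all inner forms (\cite{Ro}, \cite[\S3]{Ko}). This also holds in the orthogonal groups. On both sides, each singular class is the limit of the same number of classes having the type of $\delta t$. The factors $\Delta$ and $|D|_\ell$ are constant for $t$ near $1$. So (3) is the degree zero part of the identity for $\delta t$.
\end{proof}

For $r\ge1$, let $\cS_n(r)$ be the set of monic $P\in\Q[X]$ of degree $2n$ whose roots lie on the complex unit circle and have $p$-adic valuation $\pm r$. We always write $x_1,\dots,x_n$ for the roots of valuation $r$; the other roots are their inverses. Let $b_P\in\GL_n(\Q_p)$ be semisimple with eigenvalues $x_i$. The only class of type $P$ in $G(\Q_p)$ is that of $\bm(b_P)$. An element of $G(\R)$ of type $P$ is \emph{positive} if it fixes a point $\tau$ and has eigenvalues $x_1,\dots,x_n$ on the complex dual of $(\Lambda_\R,\tau)$. The positive elements form one class. Their centralizers are compact, because $\tau$ is a polynomial in the element.

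The number $P(-1)=\prod(1+x_i)(1+x_i^{-1})$ is positive and has valuation $-rn$. We put
\[
u(P)=\big[\sqrt{p^{rn}P(-1)}\,\big],\qquad z(P)=\frac{\prod_i(1+x_i)}{\sqrt{P(-1)}} .
\]
Then $z(P)^2=\prod x_i$ and $[p^{-rn/2}z(P)]^{-1}=u(P)$. In the Schr\"odinger model, $\tilde t$ acts as a dilation, times a positive number, times a fourth root of unity. We call this root of unity $c$.

\begin{lem}\label{values}
For one of the two choices of $\psi$, the following holds for every $P\in\cS_n(r)$ and every factorization over $\Q$.
\begin{enumerate}
\item If $\tilde\delta_p$ has type $P$ and is conjugate to $\tilde t^{\,r}\bm(a')$ with $a'\in\GL_n(\Z_p)$, then $\Delta_{P',P''}(\tilde\delta_p)=c^r$.
\item If $\tilde\delta_\infty$ is positive of type $P$, then
\[
[p^{-rn/2}z(\tilde\delta_\infty)]^{-1}\,\Delta_{P',P''}(\tilde\delta_\infty)=u(P')\,u(P'')\,\sgn R .
\]
\end{enumerate}
\end{lem}

\begin{proof}
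(1) The involution exchanges the roots of valuations $r$ and $-r$. So $E''$ is split and $\Delta_0=1$. The element $\bm(a')$ fixes the characteristic function of $\Z_p^n$, so it acts by a linear substitution. Hence $\tilde t^{\,r}\bm(a')$ acts by $c^r$ times a positive multiple of a substitution. The substitution by a matrix $b$ has trace $|\det(1-b)|_p^{-1}>0$, and the parity operator is the substitution by $-1$. The product of the two phases is therefore $c^r$.

(2) We choose $\psi$ so that the stabilizer of $\tau$ acts in the Fock model by $z$ times the symmetric algebra of the complex dual of $(\Lambda_\R,\tau)$. Then $\Theta=z/\prod(1-x_i)$ and $\Theta'=z/\prod(1+x_i)$. The left side of (2) does not depend on the lift. So we may assume that $z(\tilde\delta')=z(P')$ and $z(\tilde\delta'')=i^{n''}z(P'')$, where $i=\sqrt{-1}$. The two phases are then $1$ and $i^{n''}$, and the Teichm\"uller factor is $i^{-n''}u(P')u(P'')$. Finally, $P'(-y_j)y_j^{-n'}=\prod_i(x_i+x_i^{-1}+y_j+y_j^{-1})$ and $P'(-1)>0$. This gives $\Delta_0=\sgn R$.
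\end{proof}

We keep this choice of $\psi$ from now on.

\subsection{Counting the fixed points}\

Let $P\in\cS_n(r)$ have $s=s(P)$ distinct irreducible factors over $\Q$. Each of them defines a CM field, so a rational centralizer of type $P$ is a product of $s$ unitary groups. Its Tamagawa number is $2^s$. We choose the local measures on each factor so that their product is the Tamagawa measure. Let $\vol(P)$ be the volume of the compact real form of the centralizer, multiplied by the Kottwitz sign of that form. Let $\chi_\lambda(P)$ be the trace on $V_\lambda$ of an element of type $P$. Let $O_P(r,a)$ be the orbital integral at $b_P$ of the function $1_{p^raU_m}/\vol(U_m)$ on $\GL_n(\Q_p)$.

\begin{prop}\label{count}
Fix $m$, $a$ and $f$. For all large $r$,
\[
L_m(r,a,f)=\sum_{P\in\cS_n(r)}\frac{2^{s(P)}}{|\vol(P)|}\,\chi_\lambda(P)\,O_P(r,a)\sum_\delta\,[p^{-rn/2}z(\tilde\delta_\infty)]^{-1}\,O_{\tilde\delta^p}(f).
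\]
Here $\delta$ runs over the positive classes of type $P$ in $G(\Q)$. We write $\delta=\tilde\delta_\infty\tilde\delta_p\tilde\delta^p$ in $\wt G(\A)$, where $\tilde\delta_p$ is the lift with $\Delta_{P,1}(\tilde\delta_p)=c^r$.
\end{prop}

\begin{proof}
By Lemma \ref{frob} and Fujiwara's theorem \cite{Fu}, for large $r$ the trace is the sum of the naive local terms over the fixed points. We apply this on $\Ig_{m,K}$, to the tensor product of $\mathcal V_\lambda$ with the sign local system of the double cover.

\emph{The fixed points.} A $k$-point of the Igusa tower at infinite level is a polarized ordinary abelian variety $A$ up to quasi-isogeny, with a symplectic basis of its prime-to-$p$ rational Tate module and a basis of its \'etale rational Tate module at $p$. The latter basis determines $\iota$ by duality. The points in one polarized isogeny class form the set
\[
\mathrm{Aut}(A)\backslash\big(\GL_n(\Q_p)\times G(\A^p)\big),
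\]
where $\mathrm{Aut}(A)$ is the group of quasi-isogenies preserving the polarization. The operator $\Phi^ra$ acts by right translation by $p^ra$. A fixed point at finite level is given by an element $x$ of the product and an element $\delta\in\mathrm{Aut}(A)$ with $x^{-1}\delta x\in p^raU_m\times\mathrm{supp}f$. By positivity of the Rosati involution, $\delta$ is semisimple of some type $P\in\cS_n(r)$. It has eigenvalues $x_i$ on the \'etale Tate module.

\emph{Canonical lifts.} We claim that the isogeny classes of such pairs $(A,\delta)$ correspond to the positive classes of type $P$ in $G(\Q)$. The canonical lift is a fully faithful functor \cite{Me}, and it remains so over $\C$ because reduction of homomorphisms is injective. On the lift, $\delta$ has eigenvalues $x_i^{-1}$ on the multiplicative part of the $p$-divisible group, hence on the Lie algebra. So $\delta$ defines a positive class, which determines the pair up to isogeny.

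Conversely, let $\delta\in G(\Q)$ be positive with fixed point $\tau$. The abelian variety $A_\tau$ is of CM type, so it has good reduction over $\cO$. After an isogeny, the idempotent of $\Q_p[\delta]$ which separates the valuations $\pm r$ splits its $p$-divisible group into two groups of height $n$. By positivity their dimensions are $n$ and $0$. So the reduction is ordinary and $A_\tau$ is isogenous to its canonical lift. This proves the claim.

The centralizer of $\delta$ in $\mathrm{Aut}(A)$ is $G_\delta(\Q)$, since $\tau$ is a polynomial in $\delta$. Its centralizer in $\GL_n(\Q_p)\times G(\A^p)$ is $G_\delta(\A_f)$.

\emph{The local terms.} Lift a fixed point canonically, and write the resulting complex point as $[\tau,g]$. We choose $g_p$ so that $g_p\Lambda^-$ is the \'etale summand of the Tate module. Then $g_p^{-1}\delta g_p=\bm(p^ra')$ with $a'\in aU_m$. By Lemma \ref{values}(1), $g_p^{-1}\tilde\delta_pg_p=\tilde t^{\,r}\bm(a')$. Put $\tilde h=(g^p)^{-1}\tilde\delta^pg^p$. For $\tilde w\in\wt\cD$ above $\tau$, the composite of $\Phi^r$, $a'$ and $\tilde h$ sends $[\tilde w,\tilde g]$ to
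\[
p^{rn/2}[\tilde w,\tilde\delta_p\tilde\delta^p\tilde g]=p^{rn/2}[\tilde\delta_\infty^{-1}\tilde w,\tilde g]=z_0^{-1}[\tilde w,\tilde g],\qquad z_0=p^{-rn/2}z(\tilde\delta_\infty).
\]
By \eqref{z}, $z_0^2=\det a'$. All these maps are defined over $\cO$, so we may reduce this identity. It shows that the composite of $\Phi^r$, $(a,d)$ and $\tilde h$ acts on the fibre of $\wt\Ig$ by the sign $d/z_0\in k$. The local term of $\Phi^r\langle a\rangle f$ is therefore
\[
\vol(K)f(\tilde h)\cdot[d]^{-1}[d/z_0]\cdot\chi_\lambda(P)=\vol(K)f(\tilde h)\,[z_0]^{-1}\chi_\lambda(P).
\]
Summing over $x$ for a fixed pair $(A,\delta)$ gives the product of the two orbital integrals and of $\vol(G_\delta(\Q)\backslash G_\delta(\A_f))=2^s/|\vol(P)|$.
\end{proof}

\subsection{Stabilization}\

Let $W_\lambda$ be the representation of $\mathrm{Spin}_{2n+1}$ of highest weight $\lambda+(\frac12,\dots,\frac12)$. Thus $W_0$ is the spin representation. Both $V_\lambda$ and $W_\lambda$ have infinitesimal character $\mu=\lambda+(n,\dots,1)$, so their Weyl numerators agree. The ratio of the Weyl denominators is $\prod(x_i^{1/2}+x_i^{-1/2})$. Hence, for $g\in\mathrm{Spin}_{2n+1}$ above an element of type $P$,
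\begin{equation}\label{spin}
\tr(g\mid W_\lambda)=\chi_\lambda(P)\,\tr(g\mid W_0),\qquad\tr(g\mid W_0)=\pm\sqrt{P(-1)} .
\end{equation}
We define a twisted spin character by
\[
\xi_\lambda(P)=u(P)\,\sqrt{P(-1)}\;\chi_\lambda(P).
\]
For $J\subset\{1,\dots,n\}$, let $\lambda_J$ be the dominant weight of $\mathrm{Sp}_{2|J|}$ with infinitesimal character $(\mu_j)_{j\in J}$. Let $\varepsilon_J$ be the sign of the shuffle $(J,J^c)$ multiplied by $(-1)^{|\lambda_{J^c}|}$, where $|\lambda_{J^c}|$ is the sum of the entries.

\begin{thm}\label{stable}
Let $f$ be any genuine test function on $\wt G(\A^p)$, let $m\geq 1$ and let $a\in\GL_n(\Z_p)$. For all large $r$,
\[
L_m(r,a,f)=(c\,p^{n/2})^r\sum_{J}\varepsilon_J\sum_{P',P''}
\frac{\xi_{\lambda_J}(P')\,\xi_{\lambda_{J^c}}(P'')}{\vol(P')\vol(P'')}\;|R|_p\,O_P(r,a)\;SO_{P',P''}(f^{n',n''}).
\]
Here $J$ runs over the subsets of $\{1,\dots,n\}$, $n'=|J|$ and $n''=n-n'$. The inner sum is over $P'\in\cS_{n'}(r)$ and $P''\in\cS_{n''}(r)$ with $R\ne0$, and $P=P'(X)P''(-X)$.
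\end{thm}

\begin{proof}
Fix $P\in\cS_n(r)$. Complete a class $\delta^p$ of type $P$ in $G(\A^p)$ by the positive class at $\infty$ and the unique class at $p$. For each of the $s$ rational factors of $P$, multiply the local discriminant signs over all places. This defines $\obs(\delta^p)\in\{\pm1\}^s$. By Landherr's classification of hermitian forms, the positive rational classes correspond bijectively to the classes $\delta^p$ with $\obs(\delta^p)=1$, and such classes exist. The characters $\kappa$ of $\{\pm1\}^s$ correspond to the rational factorizations of $P$: the character $\kappa_{P',P''}$ is the product of the coordinates which belong to $P''(-X)$.

Put $C_{P',P''}=c^ru(P')u(P'')\sgn R$. For a positive rational $\delta$, Proposition \ref{transfer}(1) and Lemma \ref{values} give
\begin{equation}\label{key}
[p^{-rn/2}z(\tilde\delta_\infty)]^{-1}=C_{P',P''}\,\Delta_{P',P''}(\tilde\delta^p)
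\end{equation}
for every factorization. It follows that, for every adelic class,
\[
C_{P',P''}\,\Delta_{P',P''}(\tilde\delta^p)=\kappa_{P',P''}(\obs\delta^p)\;C_{P,1}\,\Delta_{P,1}(\tilde\delta^p).
\]
Indeed, the two sides are proportional by Proposition \ref{transfer}(2), and they agree on rational classes by \eqref{key}. For a rational class we also have $e(\delta^p)=\sgn\vol(P)$. This is because the Kottwitz signs have product $1$ and the centralizer at $p$ is a product of general linear groups.

Fourier inversion on $\{\pm1\}^s$, followed by Proposition \ref{transfer}(3), now shows that the term of $P$ in Proposition \ref{count} equals
\[
\frac{\chi_\lambda(P)\,O_P(r,a)}{\vol(P)}\sum_{P',P''}C_{P',P''}\,|D|_{\A^p}^{-1/2}\,SO_{P',P''}(f^{n',n''}).
\]
We have $\vol(P)=\vol(P')\vol(P'')$. By the product formula,
\[
|D|_{\A^p}^{-1/2}=\sqrt{P'(-1)P''(-1)}\;|R|_\infty\cdot p^{rn/2}\,|R|_p .
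\]
It remains to prove that
\begin{equation}\label{laplace}
R\,\chi_\lambda(P)=\sum_{|J|=n'}\varepsilon_J\,\chi_{\lambda_J}(P')\,\chi_{\lambda_{J^c}}(P'').
\end{equation}
Put $S_l(x)=(x^l-x^{-l})/(x-x^{-1})$ and $t_i=x_i+x_i^{-1}$. Weyl's formula reads
\[
\chi_\lambda(P)=\det\big(S_{\mu_j}(x_i)\big)\Big/\prod_{i<j}(t_i-t_j).
\]
List the roots of $P'$ first, and then the $-y_j$. The denominator is $(-1)^{n''(n''-1)/2}R$ times the denominators for $P'$ and $P''$. Expand the determinant along its first $n'$ rows and use $S_l(-y)=(-1)^{l-1}S_l(y)$. Since $\sum_{j\notin J}(\mu_j-1)-n''(n''-1)/2=|\lambda_{J^c}|$, this gives \eqref{laplace}.
\end{proof}

\section{Connection to automorphic forms of odd weight}

We now identify the term $J=\{1,\dots,n\}$ of Theorem \ref{stable} with a trace of $U_p$. We then choose test functions which isolate this term, and deduce the lifting.

\subsection{Automorphic forms of spin weight}\

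Fix a prime $q\ne p$. There is a positive definite quadratic space of dimension $2n+1$ over $\Q$ whose special orthogonal group $H$ is split at every prime other than $q$. Let $H^\sharp$ be its group $\mathrm{GSpin}$, and let $\nu$ be the similitude character. The centre of $H^\sharp$ is $\mathbb G_m$, with $\nu(t)=t^2$, and $\nu>0$ on $H^\sharp(\R)$. For $t\in\A_f^\times$, put $\zeta(t)=[\,t_p|t|\,]^{-1}$, where $|t|\in\Q_{>0}$ is the adelic norm. This is the adelic Teichm\"uller character, and $\zeta(t)=\sgn t$ for $t\in\Q^\times$.

\begin{defn}
Let $\cA$ be the space of functions $F:H^\sharp(\A_f)\to W_\lambda$ which are right invariant under an open subgroup and satisfy
\[
F(gxt)=\zeta(t)\,\frac{g}{\sqrt{\nu(g)}}\cdot F(x)\qquad(g\in H^\sharp(\Q),\ t\in\A_f^\times).
\]
An element $h\in H^\sharp(\A^p)$ acts on $\cA$ by $(hF)(x)=\big[\,|\nu(h)|^{1/2}\big]F(xh)$.
\end{defn}

The centre acts trivially, so $\cA$ is a unitary representation of $H(\A^p)$.

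Over $\Z_p$, let $\bm^\sharp:\GL_n\to H^\sharp$ be the embedding into the Siegel Levi subgroup for which $W_0$ restricts to the exterior algebra of the standard representation. Then $\nu\circ\bm^\sharp=\det$. Let $N$ be the unipotent radical which is contracted by conjugation by $\bm^\sharp(p)$. Let $\cK_m\subset H^\sharp(\Z_p)$ be the preimage of $N(\Z/p^m)$, and put $\cA_m=\cA^{\cK_m}$. On this space let $U_p$ be the double coset operator of $\bm^\sharp(p)$, and let $\langle a\rangle$ be right translation by $\bm^\sharp(a)$. Then $U_p^r\langle a\rangle$ is the double coset operator of $\bm^\sharp(p^ra)$.

\subsection{The trace of $U_p$}\

\begin{lem}\label{descent}
Every element of $\cK_m\bm^\sharp(p^ra)\cK_m$ is conjugate under $\cK_m$ to an element $e\,\bm^\sharp(b)$ with $e\in1+p^m\Z_p$ and $b\in p^raU_m$. Let $\phi$ be the characteristic function of the image of this double coset in $H(\Q_p)$, divided by the volume of the image of $\cK_m$. For $\gamma$ of type $P\in\cS_n(r)$ we have $O_\gamma(\phi)=O_P(r,a)$.
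\end{lem}

\begin{proof}
Let $MN$ be the Siegel parabolic subgroup. We may start from an element $h\in\bm^\sharp(p^ra)\cK_m$. The set $\cK_mMN/MN$ is a residue disc in the flag variety, parametrized by the opposite unipotent group $\overline N\cap\cK_m$. On this disc $\cK_m$ acts by isometries and $\bm^\sharp(p^ra)^{-1}$ is a strict contraction. So $h$ has a fixed point there. After conjugation by an element of $\overline N\cap\cK_m$, we may assume that $h\in\bm^\sharp(p^ra)(\cK_m\cap MN)$. A further conjugation gives $h=\mathbf n\,y$, with $\mathbf n\in N(\Z_p)$ and $y=e\,\bm^\sharp(b)$ as in the statement. The product $v=\mathbf n\,(y\mathbf ny^{-1})(y^2\mathbf ny^{-2})\cdots$ converges in $N(\Z_p)$, and $v^{-1}hv=y$.

Let $\gamma$ be the image of $\bm^\sharp(b_P)$. An element which conjugates $\gamma$ to the image of such a $y$ preserves the decomposition of the quadratic space by valuations of eigenvalues. So it lies in the Levi subgroup $\GL_n(\Q_p)$ of $H(\Q_p)$. It follows that the cosets modulo $\cK_m$ which conjugate $\gamma$ into the support of $\phi$ correspond bijectively to the cosets $xU_m$ with $x^{-1}b_Px\in p^raU_m$. The bijection is equivariant for the common centralizer, so the orbital integrals agree.
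\end{proof}

A test function on $H(\Q_q)$ is \emph{stable cuspidal} if its regular orbital integrals vanish on non-elliptic elements and depend only on the characteristic polynomial.

\begin{prop}\label{Up}
Let $f'=\bigotimes f'_\ell$ be a test function on $H(\A^p)$ with $f'_q$ stable cuspidal. For $r\ge1$,
\[
\tr\big(U_p^r\langle a\rangle f'\mid\cA_m\big)=2\sum_{P\in\cS_n(r)}\frac{\xi_\lambda(P)}{\vol(P)}\,O_P(r,a)\,SO_P(f').
\]
\end{prop}

\begin{proof}
We use the trace formula for the compact quotient $H(\Q)\backslash H(\A_f)$. By Lemma \ref{descent}, only classes $\gamma\in H(\Q)$ of some type $P\in\cS_n(r)$ contribute. Their centralizers are connected.

The trace on $W_0$ of a lift $g\in H^\sharp(\Q)$ of $\gamma$ is a non-zero rational number. We scale $g$ so that this trace is $1$. By \eqref{spin}, $\nu(g)=P(-1)^{-1}$, and $g/\sqrt{\nu(g)}$ has trace $\sqrt{P(-1)}\,\chi_\lambda(P)$ on $W_\lambda$. The twist away from $p$ contributes
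\[
\big[\,|\nu(g)|_{\A^p}^{1/2}\big]=\big[\sqrt{p^{rn}P(-1)}\,\big]=u(P).
\]
By Lemma \ref{descent}, every element of the double coset at $p$ has trace $\equiv1\pmod p$ on $W_0$. So if a conjugate of $g$ is a scalar multiple of such an element, the scalar lies in $1+p\Z_p$, where $\zeta$ is trivial. The trace formula therefore reads
\[
\tr\big(U_p^r\langle a\rangle f'\mid\cA_m\big)=\sum_P\frac{2^{s(P)}}{\vol(P)}\,\xi_\lambda(P)\,O_P(r,a)\sum_\gamma e(\gamma^p)\,O_{\gamma^p}(f'),
\]
where $\gamma$ runs over the rational classes of type $P$. As before, we have used $e(\gamma^p)=\sgn\vol(P)$.

Define $\obs\in\{\pm1\}^s$ for the adelic classes of type $P$ as in the proof of Theorem \ref{stable}. The rational classes are again those with $\obs=1$. Now $\obs$ takes values in the subgroup of vectors with product $1$. Indeed, the product of the signs at each place is prescribed by the Hasse invariant, and the Hasse invariants satisfy the product formula.

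By the germ argument of Proposition \ref{transfer}, $e(\gamma_q)O_{\gamma_q}(f'_q)$ depends only on $P$. It vanishes unless every irreducible factor of $P$ over $\Q_q$ is self-reciprocal. In that case, varying $\gamma_q$ alone moves $\obs$ through the whole subgroup, each value being taken equally often. So the inner sum equals $2^{1-s}SO_P(f')$.
\end{proof}

\subsection{Related test functions}\

\begin{defn}
Factorizable test functions $f$ on $\wt G(\A^p)$ and $f'$ on $H(\A^p)$ are \emph{related} if $f$ is genuine and:
\begin{enumerate}
\item $f'_\ell$ and $f_\ell^{n,0}$ have the same regular stable orbital integrals for every $\ell\neq p$;
\item $f'_q$ is stable cuspidal;
\item the regular stable orbital integrals of $f_q^{n',n''}$ vanish for $n''>0$.
\end{enumerate}
\end{defn}

By the germ argument, (1) and (3) then hold for all the types of \S\ref{classes}.

For odd $\ell\neq q$, the Satake isomorphisms identify the genuine spherical Hecke algebra of $\wt G(\Q_\ell)$ with the spherical Hecke algebra of $H(\Q_\ell)$. Luo \cite{Luo} proved that corresponding elements satisfy (1). At the remaining primes we use a theorem of Li \cite{Li3}: on cuspidal functions, transfer is an isomorphism from the space of genuine orbital integrals onto the direct sum, over all $(n',n'')$, of the spaces of cuspidal stable orbital integrals. Here cuspidal means vanishing on the non-elliptic regular elements.

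Let $f^{EP}$ be the Euler--Poincar\'e function on $H(\Q_q)$. We recall its properties from \cite[\S2]{Ko}. Its orbital integral at a regular element is the inverse of the volume of the centralizer if the element is elliptic, and is zero otherwise. So $f^{EP}$ is stable cuspidal. Its orbital integrals vanish at all non-elliptic semisimple elements, and $f^{EP}(1)\ne0$. Its trace on an irreducible unitary representation is zero, except on the trivial representation and on the Steinberg representation $\mathrm{St}$, where it is $\pm1$.

\begin{lem}\label{exist}
Every factorizable $f'$ with $f'_q=f^{EP}$ is related to some $f$. At the odd primes $\ell\ne q$ where $f'_\ell$ is spherical, we may take for $f_\ell$ the corresponding spherical function.
\end{lem}

\begin{proof}
An elliptic regular type has the same number of classes in the split and the non-split orthogonal group. So $f^{EP}$ has the same stable orbital integrals as the Euler--Poincar\'e function of the split group, and Li's theorem provides $f_q$.

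It remains to show that, at any prime, every stable orbital integral $\varphi$ on the split group $\SO_{2n+1}$ comes from some $f^{n,0}$. The Levi subgroups of $G$ and of $\SO_{2n+1}$ correspond bijectively and have the same Weyl groups. The transfer $f\mapsto f^{n,0}$ commutes with constant terms. Suppose that the constant terms of $\varphi$ vanish on the Levi subgroups of semisimple rank less than $j$. Its constant terms in rank $j$ are then cuspidal and Weyl invariant. By Li's theorem for the Levi subgroups, they are transfers of cuspidal genuine orbital integrals, which we make Weyl invariant by averaging. By the trace Paley--Wiener theorem for $\wt G$ (see \cite{Li3}), these are the constant terms of a function $f$ whose constant terms in smaller rank vanish. Subtract the stable orbital integrals of $f^{n,0}$ from $\varphi$, and repeat for $j=0,\dots,n$.
\end{proof}

\subsection{The Shintani lifting in odd weight}\

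Let $K'=\prod_{\ell\ne p,q}K'_\ell$ be a compact open subgroup of the adelic points of $H$ away from $p$ and $q$. Let $S$ be a finite set of primes, not containing $p$, which contains $2$, $q$ and the primes where $K'_\ell$ is not hyperspecial. Let $\T$ be the spherical Hecke algebra away from $S$ and $p$, identified for $\wt G$ and $H$ as above. The space
\[
\mathcal M=\mathrm{Hom}_{H(\Q_q)}\big(\mathrm{St},\cA_m^{K'}\big)
\]
is finite-dimensional, and $\T$, $U_p$ and the $\langle a\rangle$ act on it. We can now state and prove the main theorem.

\begin{thm}\label{main}
Let $n\ge1$, let $p$ be odd, and let $\lambda$ and $m\ge1$ be arbitrary.
\begin{enumerate}
\item If $f$ and $f'$ are related, then for all $r\ge1$ and $a\in\GL_n(\Z_p)$,
\[
\sum_i(-1)^i\tr\big(\Phi^r\langle a\rangle f\mid H^i_m\big)=\tfrac12\,(c\,p^{n/2})^r\,\tr\big(U_p^r\langle a\rangle f'\mid\cA_m\big).
\]
\item There is a genuine test function $f_S$ at the primes of $S$ such that, for all $T\in\T$, $r\ge1$ and $a\in\GL_n(\Z_p)$,
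\[
\sum_i(-1)^i\tr\big(\Phi^r\langle a\rangle f_ST\mid H^i_m\big)=(c\,p^{n/2})^r\,\tr\big(U_p^r\langle a\rangle T\mid\mathcal M\big).
\]
\item Let $F\in\mathcal M$ be an eigenvector for $\T$ and $U_p$, with $U_p$-eigenvalue $\alpha\ne0$. Then some $H^i_m$ contains a non-zero class, spherical away from $S$, with the same $\T$-eigenvalues as $F$ and with Frobenius eigenvalue $c\,p^{n/2}\alpha$. Such eigenvectors $F$ exist whenever $K'$ is small enough.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Since $f$ and $f'$ are related, only the term $J=\{1,\dots,n\}$ survives in Theorem \ref{stable}. For this term $\varepsilon_J=1$, $P''=1$ and $R=1$. Comparison with Proposition \ref{Up} gives the identity for large $r$. Each side is a finite linear combination of $r$-th powers of non-zero complex numbers, because $\Phi$ and $U_p$ commute with the other operators. So the identity holds for all $r\ge1$.

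(2) Apply (1) and Lemma \ref{exist} to $f'=f^{EP}\otimes e_{K'}T$, where $e_{K'}$ is the idempotent of $K'$. The components of $f$ at $S$ can be chosen independently of $T$. If $H(\Q_q)$ is compact, its Steinberg representation is the trivial one. If it is not compact, the trivial representation does not occur in $\cA$. Indeed, let $F$ be invariant under $\mathrm{Spin}(\Q_q)$. By strong approximation, each value of $F$ is fixed by a dense subgroup of $\mathrm{Spin}(\R)$. As $W_\lambda$ is irreducible and non-trivial, $F=0$. In both cases the trace on $\cA_m$ in (1) is, up to a fixed sign, the trace on $\mathcal M$. We absorb this sign and the factor $\frac12$ into $f_S$.

(3) Take $a=1$ in (2), and decompose both sides into generalized eigenspaces. On the left we work at a finite level at which $f_S$ is bi-invariant. The functions $(r,T)\mapsto\beta^r\chi(T)$, for $\beta\ne0$ and $\chi$ a character of $\T$, are linearly independent. The one attached to $F$, with $\beta=c\,p^{n/2}\alpha$, has a positive coefficient on the right. So the corresponding generalized eigenspace is non-zero in some $H^i_m$, and it contains an eigenvector.

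For the last assertion, take $K'$ so small that one of its factors is torsion-free. Apply the trace formula to $f^{EP}\otimes e_{K'}$ on the vectors of $\cA$ which are fixed by a pro-$p$ Iwahori subgroup containing $\cK_1$. A contributing element of $H(\Q)$ lies in a compact subgroup at every place. It has finite order, and so it is $1$. The trace is thus a non-zero multiple of $f^{EP}(1)\dim W_\lambda$, and $\mathcal M$ contains non-zero vectors fixed by the pro-$p$ Iwahori subgroup. On these vectors $U_p$ acts as a double coset operator of the pro-$p$ Iwahori--Hecke algebra, and all such operators are invertible over $\C$. So $U_p$ has a non-zero eigenvalue on $\mathcal M$.
\end{proof}

\begin{rmk}
The operator $U_p$ has degree $p^{n^2}$. If $F$ generates a tempered principal series at $p$, then $|\alpha|=p^{n^2/2}$, and the Frobenius eigenvalue of its lift has absolute value $p^{n(n+1)/2}$. This is the size expected for the Frobenius of $\mathbb F_{p^2}$ in the middle degree of $\wt\Ig$.
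\end{rmk}

\begin{rmk}
For $n=1$, the group $H^\sharp$ is the multiplicative group of the quaternion algebra ramified at $q$ and $\infty$, and $W_\lambda=\mathrm{Sym}^{2\lambda+1}$. By the Jacquet--Langlands correspondence, the eigenvectors $F$ come from cusp forms of odd weight $2\lambda+3$ which are special at $q$. These are classical weights at which the interpolation formulas of \cite{St} and \cite{Pa} give no information.
\end{rmk}

The following diagram places the result beside the classical one in genus one. The vertical lines indicate $p$-adic variation of the weight, and Theorem \ref{main} provides the lower arrow on Hecke eigensystems in every genus.
\[
\xymatrix@C=5em{
\text{even weight }2w-1\ar[r]^-{\text{Shintani}}\ar@{.}[d]&\text{holomorphic forms of weight }w\in\tfrac12+\Z\ar@{.}[d]\\
\text{odd weight }2w-1\ar[r]^-{\text{Theorem \ref{main}}}&H^*_c(\wt\Ig,\mathcal V_{w-2})^-,\quad w\in\Z}
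\]

\end{document}
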